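\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Accessibility classes of partially hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Es}{E^s}
\newcommand{\Ec}{E^c}
\newcommand{\Eu}{E^u}
\newcommand{\Ws}{W^s}
\newcommand{\Wu}{W^u}
\newcommand{\inv}{^{-1}}
\newcommand{\ep}{\epsilon}
\newcommand{\hH}{\widehat H}
\newcommand{\cH}{\check H}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem*{conjecture}{Conjecture}
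\theoremstyle{remark}
\newtheorem*{notation}{\textbf{Notation}}

\begin{document}

\begin{abstract}
This paper determines the structure of the partition into accessibility classes for every center bunched $C^2$ partially hyperbolic diffeomorphism. The center bundle may have any dimension and need not be integrable. Each class is an injectively immersed $C^1$ submanifold, as conjectured by Wilkinson, and the classes of any one dimension form a locally closed $C^1$ lamination. If volume is preserved, almost every ergodic component is given by a transverse measure on one of these finitely many laminations. The paper also shows, with no bunching assumption, that every accessibility class is locally compact in its intrinsic topology.
\end{abstract}

\maketitle

\section{Introduction}

A family of vector fields divides a manifold into orbits. If the fields are smooth, the orbits are immersed submanifolds and fit together in a singular foliation \cite{Sus}. If the fields are only continuous, there are no Lie brackets, the endpoint of a path is not a differentiable function of the path, and the usual proofs fail at the first step. This is the situation in partially hyperbolic dynamics, where the orbits in question govern the ergodic theory of the system. This paper shows that, for a large class of such systems, the smooth picture holds anyway.

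\medskip

A diffeomorphism $f$ of a closed manifold $M$ is \emph{partially hyperbolic} if it preserves a splitting
\[
    TM = \Es \oplus \Ec \oplus \Eu
\]
into a contracted bundle, an intermediate bundle, and an expanded bundle. (See Appendix \ref{sec-define}.) The bundles $\Es$ and $\Eu$ are tangent to foliations, but they are usually no better than H\"older continuous. The \emph{accessibility class} $AC(x)$ consists of the points joined to $x$ by finitely many arcs in stable and unstable leaves, and $f$ is \emph{accessible} if there is only one class. These notions go back to Brin and Pesin \cite{BP} and are the basis of the program of Pugh and Shub on stable ergodicity \cite{PS}. Burns and Wilkinson proved that an accessible, volume-preserving $C^2$ system is ergodic if it is \emph{center bunched} \cite{BW}. This condition limits the non-conformality of $Tf$ on $\Ec$. It is $C^1$-open, and it holds whenever $\Ec$ is one-dimensional.

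Much less is known about systems which are not accessible. Hammerlindl asked for a description of the non-ergodic systems, and asked whether their ergodic components are their accessibility classes \cite{Ham}. He answered both questions for certain families with one-dimensional center. A key step was to show that the non-open classes form a $C^1$ lamination. For centers of dimension three or more, the more basic question of what a single class looks like has remained open. Wilkinson proposed the following answer \cite{Wil}; see also \cite{RHV}.

\begin{conjecture}
The accessibility classes of an $r$-bunched $C^r$ partially hyperbolic diffeomorphism are injectively immersed $C^r$ submanifolds.
\end{conjecture}

Here $1$-bunching is center bunching. This paper proves the case $r=1$ for $C^2$ diffeomorphisms, describes how the classes fit together, and derives the form of the ergodic decomposition.

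One example shows what to expect. Let $A$ be a hyperbolic automorphism of $\bbT^2$, regard $S^3$ as the unit sphere in $\mathbb{C}^2$, and define $f$ on $\bbT^2 \times S^3$ by
\[
    f(v,z_1,z_2) = (Av,\ e^{i\theta_1(v)} z_1,\ e^{i\theta_2(v)} z_2).
\]
For typical functions $\theta_1$ and $\theta_2$, the classes are the level sets of $|z_1|$ \cite{BW-skew}. There is an open set foliated by $4$-tori, and these collapse onto two $3$-tori. A perturbation of $f$ has no reason to respect any group action. Still, the results below show that every $C^2$ diffeomorphism $C^1$-close to $f$ has a decomposition of the same kind: finitely many invariant sets, each laminated by classes of one dimension, and each accumulating only on sets where the dimension is smaller.

\section{Statement of results} \label{sec-results}

Throughout, $M$ is a closed connected manifold of dimension $d$. Dynamical coherence is assumed only in \eqref{cor-higher}.

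\begin{thm} \label{thm-manifold}
Suppose $f:M \to M$ is a center bunched $C^2$ partially hyperbolic diffeomorphism. Then every accessibility class is an injectively immersed $C^1$ submanifold.
\end{thm}

In particular, a class is either open or of zero volume. Define $f$-invariant sets
\[
    M_k = \{ x \in M : \dim AC(x) = k \}.
\]
Let $B^j$ denote an open ball in $\bbR^j$. A \emph{lamination box} for $M_k$ is a $C^1$ chart $U \to B^k \times B^{d-k}$ which takes $U \cap M_k$ to $B^k \times \Sigma$, where $\Sigma$ is closed in $B^{d-k}$ and each $B^k \times \{t\}$ with $t \in \Sigma$ is an open piece of one class.

\begin{thm} \label{thm-lam}
Let $f$ be as in \eqref{thm-manifold}. Then
\begin{enumerate}
    \item the function $x \mapsto \dim AC(x)$ is lower semicontinuous, so that each $M_k$ is locally closed, and
    \item every point of $M_k$ lies in a lamination box for $M_k$.
\end{enumerate}
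\end{thm}

Thus the failure of accessibility always has a smooth cause.

\begin{cor} \label{cor-dichotomy}
Let $f$ be as in \eqref{thm-manifold}. Exactly one of the following occurs.
\begin{enumerate}
    \item $f$ is accessible.
    \item There is a non-empty compact $f$-invariant $C^1$ lamination of positive codimension whose leaves are accessibility classes.
\end{enumerate}
In the second case, if every class is dense, then the classes form a $C^1$ foliation of $M$.
\end{cor}

By \cite{BW}, every such $f$ which preserves volume and is not ergodic falls in the second case. The laminations also give its ergodic decomposition. If $\mu$ is a smooth measure, then in a lamination box with coordinates $(a,t)$ it has the form $\rho(a,t)\,da\,dt$ with $\rho$ continuous and positive.

\begin{thm} \label{thm-decomp}
Suppose $f$ is as in \eqref{thm-manifold} and preserves a smooth probability measure $\mu$. For almost every $x$, the ergodic component $\mu_x$ has the following properties, where $k = \dim AC(x)$.
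\begin{enumerate}
    \item $\mu_x(M_k) = 1$, and $M_k$ is covered by lamination boxes in each of which
    \[
        \mu_x = \rho(a,t)\,da\,d\lambda_x(t)
    \]
    for some measure $\lambda_x$ on $\Sigma$.
    \item The support of $\mu_x$ is the closure of\, $\bigcup_{n \in \bbZ} f^n(AC(x))$.
    \item If $AC(x)$ is a periodic compact submanifold, then $\mu_x$ is given by a positive continuous density on its orbit.
\end{enumerate}
\end{thm}

The transverse measures $\lambda_x$ cannot be removed from the statement. Section \ref{sec-example} gives a system whose ergodic components are neither the classes nor their closures.

The first step toward these theorems needs no bunching. Each class carries a \emph{leaf topology}, the finest topology in which the endpoint of a path with a fixed starting point and a fixed number of stable and unstable legs depends continuously on the path. The manifold structure in \eqref{thm-manifold} is that of the leaf topology.

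\begin{thm} \label{thm-lc}
For any partially hyperbolic $C^1$ diffeomorphism, every accessibility class is locally compact in its leaf topology, and its inclusion in $M$ is locally an embedding.
\end{thm}

Finally, combining \eqref{thm-manifold} with known regularity results gives higher smoothness.

\begin{cor} \label{cor-higher}
Suppose $f$ is a $C^\infty$, dynamically coherent, $r$-bunched partially hyperbolic diffeomorphism. Then the classes meet the center leaves in immersed $C^r$ submanifolds. If this bunching holds for every $r$, then the classes are immersed $C^\infty$ submanifolds.
\end{cor}

\section{Low-dimensional centers} \label{sec-earlier}

When $\dim \Ec = 1$, F.~Rodriguez Hertz, J.~Rodriguez Hertz, and Ures showed that a class is either open or a hypersurface tangent to $\Es \oplus \Eu$, and that the hypersurfaces form a lamination \cite{RHRHU}. Hammerlindl proved that this lamination is $C^1$ for $C^2$ systems \cite{Ham}. Together, these results are the case $\dim \Ec = 1$ of \eqref{thm-manifold} and \eqref{thm-lam}.

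The study of two-dimensional centers began with the work of F.~Rodriguez Hertz on toral automorphisms \cite{RH}. J.~Rodriguez Hertz and V\'asquez proved that the classes are then always topological manifolds, and that they are $C^1$ under coherence and bunching hypotheses \cite{RHV}. Horita and Sambarino showed, for certain coherent systems, that the classes meeting a center disc in curves form a lamination there \cite{HS}. This structure theory is used in \cite{HS,LP} to prove density of accessibility, and Avila and Viana proved its stability by related methods \cite{AV}. These arguments depend on the fact that an arc locally separates a surface. For larger centers, the classes are understood when a Lie group acts along the center \cite{BW-skew}, and Leguil and Zhang showed that they are open for typical systems in certain strongly pinched families \cite{LZ}.

The source of smoothness in \cite{RHV} is homogeneity. Repov\v{s}, Skopenkov, and \v{S}\v{c}epin proved that a locally compact, $C^1$-homogeneous subset of a manifold is a submanifold \cite{RSS}, and Wilkinson extended this to $C^r$ \cite{Wil}. What has been missing in higher dimension is local compactness, which \eqref{thm-lc} supplies.

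The present paper does not settle the conjecture for $r>1$ in the absence of coherence, or with the minimal smoothness of $f$ that it asks for. It also leaves the following open.

\begin{question}
Without center bunching, is every accessibility class a topological manifold?
\end{question}

\section{Outline} \label{sec-outline}

Section \ref{sec-words} realizes the classes as the orbits of finitely many continuous flows. Section \ref{sec-lc} proves that such an orbit is locally compact. If the orbit has topological dimension $k$, then it carries a relative $k$-cycle, and a homotopy inside the orbit has no room to move the support of this cycle. The support is therefore a locally compact neighbourhood in the orbit. This use of dimension theory is modelled on the work of Gleason and Palais on topological groups \cite{GP}.

Section \ref{sec-hol} shows that a path can be copied at nearby starting points in such a way that its endpoint moves differentiably. This replaces the $C^1$ holonomies between center leaves \cite{PSW}, and is a pointwise form of the estimates for fake foliations in \cite{BW}. It is the only place in the proofs of \eqref{thm-manifold} and \eqref{thm-lam} where bunching is used. Section \ref{sec-smooth} then proves \eqref{thm-manifold} by a homogeneity argument in the spirit of \cite{RSS}.

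To compare different classes, one needs more. A family of paths may cover an open piece of a class as a Peano curve covers a square, and such a family says nothing about nearby classes. Section \ref{sec-essential} constructs a family which covers with degree one. The idea of iterating small steps and then applying degree theory comes from Goto's proof of Yamabe's theorem on subgroups of Lie groups \cite{Goto}. Section \ref{sec-lam} uses these families to prove \eqref{thm-lam}. As in \cite{Ham}, the charts come from Whitney's extension theorem. Section \ref{sec-proving} deduces \eqref{thm-decomp} and \eqref{cor-higher}.

\section{Words} \label{sec-words}

In this section, $f$ is any partially hyperbolic $C^1$ diffeomorphism.

Cover $M$ by finitely many smooth charts in each of which $\Es$ projects isomorphically onto the first $\dim \Es$ coordinates and $\Eu$ onto the last $\dim \Eu$. Let $\{\rho_i\}$ be a subordinate partition of unity. In the $i$-th chart, lift the corresponding coordinate vector fields to $\Es$ and to $\Eu$, and multiply them by a smooth compactly supported function equal to one near $\supp \rho_i$. An integral curve of one of these continuous fields stays in a stable or unstable leaf, and on that leaf the field is $C^1$ in the coordinates used for the lift. Hence integral curves are unique, and the fields generate continuous flows $\phi^1,\dots,\phi^\ell$. Extend this list periodically.

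A \emph{word} is a vector $w \in \bbR^N$, where $N$ is a multiple of $\ell$. It acts on $M$ by the homeomorphism
\[
    wx = \phi^N_{w_N} \circ \cdots \circ \phi^1_{w_1}(x).
\]
A word is \emph{trivial} if it acts as the identity. Concatenation defines a product $ww'$. Reversing the order and the signs, and padding with zeros, defines an inverse $w\inv$. Both operations are continuous. A compact set, a convergent sequence, or a continuous family of words is always understood to lie in a single $\bbR^N$.

\begin{lemma} \label{lemma-leg}
There is $\delta>0$ and, for $y \in \Ws_\delta(x)$, a word $[x,y]$ depending continuously on $(x,y)$ such that $[x,y]\,x = y$ and $[x,x]=0$. The same holds for $y \in \Wu_\delta(x)$.
\end{lemma}
\begin{proof}
In exponential coordinates at $x$, the local stable leaf is a graph over $\Es_x$. Lifting a straight segment gives a path $c:[0,1] \to \Ws(x)$ from $x$ to $y$ which depends continuously on $(x,y)$. Put $t_i = \sum_{j \le i} \rho_j(x)$. If $\rho_i(x) > 0$ and $\delta$ is small, one moves from $c(t_{i-1})$ to $c(t_i)$ by the stable flows of the $i$-th chart, for times equal to the differences of the coordinates. If $\rho_i(x)=0$, take these times to be zero.
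\end{proof}

Consequently, $AC(x)$ is the set of all points $wx$. Call a set $S$ \emph{leaf-open} if $\{w \in \bbR^N : wx \in S\}$ is open for every $x$ and $N$. By \eqref{lemma-leg}, this defines the leaf topology of Section \ref{sec-results}. In particular, it does not depend on the choice of flows and is preserved by $f$. It is finer than the topology of $M$, and each word acts on it by a homeomorphism. The adjective \emph{leafwise} will refer to this topology.

\section{Local compactness} \label{sec-lc}

Words, orbits, and the leaf topology make sense for any finite list of continuous flows. We will need this generality in Section \ref{sec-essential}.

\begin{assumption}
In this section, the flows act on a second countable topological manifold $X$.
\end{assumption}

A \emph{plaque} is a leaf-open subset of one orbit which is locally closed in $X$ and on which the leaf topology agrees with the topology of $X$. The following implies \eqref{thm-lc}.

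\begin{prop} \label{prop-plaque}
Every $x \in X$ lies in a plaque. Moreover, there is a word of the form $w_0 = v\inv v$ such that the image of any neighbourhood of $w_0$ under $w \mapsto wx$ is a leafwise neighbourhood of $x$.
\end{prop}

We use \v{C}ech cohomology with integer coefficients. For a compact metrizable pair, $\cH^k(Y,Z) = \cH^k_c(Y \setminus Z)$. By Alexandrov's theorem, if $Y$ has finite covering dimension, then $\dim Y$ is the largest $k$ such that $\cH^k_c(U) \ne 0$ for some open $U \subset Y$ \cite[Chapter VIII]{HW}.

Call a homomorphism $z:\cH^k(Y,Z) \to \bbR/\bbZ$ a \emph{$k$-cycle} of $(Y,Z)$. Cycles push forward under maps of pairs, and homotopic maps give the same result. Say that $z$ \emph{vanishes} on an open set $U \subset Y \setminus Z$ if it is zero on the image of $\cH^k_c(U)$. Its \emph{support} is the complement in $Y \setminus Z$ of the union of all such sets.

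\begin{lemma} \label{lemma-cycle}
Suppose $\dim Y \le k$.
\begin{enumerate}
    \item A non-zero $k$-cycle of $(Y,Z)$ has non-empty support.
    \item If $i:(K,F) \to (Y,Z)$ is an injective map of compact pairs and $z$ is a $k$-cycle of $(K,F)$, then $\supp i_*z = i(\supp z) \setminus Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
For open sets $U$ and $U'$, the sequence
\[
    \cH^k_c(U) \oplus \cH^k_c(U') \to \cH^k_c(U \cup U') \to \cH^{k+1}_c(U \cap U') = 0
\]
is exact. So a cycle which vanishes on two sets vanishes on their union. Every class in $\cH^k_c(Y \setminus Z)$ comes from a relatively compact open subset, and (1) follows.

For (2), regard $i$ as an inclusion. If $U \subset Y \setminus Z$ is open, then
\[
    \cH^k_c(U) \to \cH^k_c(U \cap K) \to \cH^{k+1}_c(U \setminus K) = 0
\]
is exact. Hence $i_*z$ vanishes on $U$ if and only if $z$ vanishes on $U \cap K$.
\end{proof}

\begin{proof}[Proof of \eqref{prop-plaque}]
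Let $k \le \dim X$ be the largest dimension of a compact subset of the orbit of $x$. Choose a compact pair $(K,F)$ in the orbit with a non-zero $k$-cycle $z$, and let $S = \supp z$. This set is non-empty and closed in $X \setminus F$. It has the following property.

\begin{quote}
$(*)$ If $g_t$, $0 \le t \le 1$, is a path of words with $g_0$ trivial, and $y$ is a point with $g_t y \notin F$ for all $t$, then $y \in S$ if and only if $g_1 y \in S$.
\end{quote}
Indeed, put $Y = \bigcup_t g_t\inv K$ and $Z = \bigcup_t g_t\inv F$. Then $Y$ is a compact subset of the orbit, so $\dim Y \le k$. The maps $g_0\inv$ and $g_1\inv$ from $(K,F)$ to $(Y,Z)$ are injective and homotopic. By \eqref{lemma-cycle}, $S \setminus Z = g_1\inv S \setminus Z$. Since $y \notin Z$, this proves $(*)$.

Suppose $wy \in S$ and $w'$ is close to $w$. Applying $(*)$ to the point $wy$ and the words $((1-t)w + tw')\,w\inv$ gives $w'y \in S$. Thus $S$ is leaf-open.

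The next step is a Baire argument of the kind used by Effros \cite{Eff}. Consider the countably many closed rational cubes $B$, in all of the spaces $\bbR^N$, for which $Bx \subset S$. The boundary in $S$ of each compact set $Bx$ is nowhere dense. As $S$ is locally compact, some point $vx \in S$ lies in none of these boundaries. Every neighbourhood of $v$ contains such a cube $B$ with $v \in B$, and then $Bx$ is a neighbourhood of $vx$ in $S$.

Replace $S$ and $F$ by $v\inv S$ and $v\inv F$. Property $(*)$ still holds. Now every neighbourhood of $w_0 = v\inv v$ has an image which contains a neighbourhood of $x$ in $S$. So the two topologies on $S$ agree at $x$. If $w$ is close to $w_0$, then $(*)$, applied to the segment from $w_0$ to $w$, shows that $w$ maps a neighbourhood of $x$ in $S$ onto a neighbourhood of $wx$ in $S$. As $w$ is a homeomorphism for both topologies, they agree at $wx$ as well. Therefore a small open neighbourhood of $x$ in $S$ is a plaque.
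\end{proof}

\begin{cor} \label{cor-joint}
If $y_n \to y$ leafwise, then for large $n$ one can write $y_n = u_n y$ where $u_n$ converges to a word of the form $v\inv v$. Consequently, $(w,y) \mapsto wy$ is jointly continuous for the leaf topology.
\end{cor}
\begin{proof}
The first statement restates \eqref{prop-plaque}. If also $w_n \to w$, then $w_n y_n = w_n u_n y \to wy$ leafwise. Sequences suffice, since plaques are metrizable.
\end{proof}

The next statement is a form of the density of deformation paths in \cite{AV}.

\begin{cor} \label{cor-paths}
Every continuous path $c$ in a plaque $S$ is a uniform limit of paths in $S$ of the form $s \mapsto u(s)\,c(0)$, where $u$ is a continuous path of words.
\end{cor}
\begin{proof}
Fix $\ep>0$. By \eqref{prop-plaque}, each $y \in S$ has a neighbourhood in $S$ of the form $By$, of diameter less than $\ep$, where $B$ is a ball of words. Any two points $wy$ and $w'y$ of $By$ are joined inside $By$ by a path $g_t(wy)$, where $g_t = ((1-t)w+tw')\,w\inv$ and $g_0$ is trivial. Subdivide $c$ into arcs, each lying in one such neighbourhood. Multiply the corresponding families $g_t$, and let their parameters run from $0$ to $1$ one after another.
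\end{proof}

\section{Holonomy} \label{sec-hol}

\begin{assumption}
From now on, $f$ is $C^2$ and center bunched.
\end{assumption}

\begin{notation}
For nearby points, $y-x$ denotes $\exp_x\inv(y)$. Up to an error $o(d(x,y))$, it may be computed in any $C^1$ chart. The projection onto $\Ec$ along $\Es \oplus \Eu$ is written $\pi^c$.
\end{notation}

\begin{prop} \label{prop-hol}
Each flow $\phi^i$ lifts to a continuous flow of vector bundle automorphisms of $\Ec$. Thus each word gives linear maps $H_w(x):\Ec_x \to \Ec_{wx}$.

For any compact set $\cK$ of words, there is a continuous family of words $\tau(w,x,y)$, defined for $w \in \cK$ and $d(x,y)$ small, with these properties.
\begin{enumerate}
    \item $\tau(w,x,x)$ acts on $M$ and on $\Ec$ exactly as $w$ does.
    \item Uniformly in $w$ and $x$,
    \[
        \tau(w,x,y)\,y - wx = H_w(x)\,\pi^c(y-x) + o(d(x,y)).
    \]
\end{enumerate}
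\end{prop}

We first treat one stable leg. Write $m(\cdot)$ for the conorm of a linear map. Center bunching gives a metric and smooth positive functions $\nu < 1 < \sigma$ such that, with $\beta = \nu\sigma$,
\[
    \|Tf|_{\Es}\| < \nu, \qquad
    \beta < m(Tf|_{E^{cu}}), \qquad
    \|Tf|_{E^{cs}}\| < \sigma < m(Tf|_{\Eu}).
\]
In the notation of the appendix, take the splitting nearly orthogonal and $\sigma$ slightly larger than $\max(\hat\gamma\inv,1)$. Write $\nu_j = \nu(x)\cdots\nu(f^{j-1}x)$, and define $\sigma_j$ and $\beta_j$ likewise. Moving $x$ along its stable leaf changes these products by factors bounded independently of $j$.

Suppose $\bar x \in \Ws(x)$. Call $v \in \Ec_x$ and $\bar v \in \Ec_{\bar x}$ \emph{asymptotic} if
\[
    |Tf^j \bar v - Tf^j v| = O(\beta_j) \quad \text{as } j \to \infty,
\]
where the difference is taken in the exponential chart at $f^j x$. Using the charts along another orbit in the same stable leaf adds an error $O(\nu_j \sigma_j) = O(\beta_j)$. So this is an equivalence relation. It respects linear combinations, and a zero vector is asymptotic only to zero vectors.

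By the plaque family theorem \cite[Theorem 5.5]{HPS}, there are discs $P(x)$, tangent to $E^{cs}$ at $x$ and varying continuously in the $C^1$ topology, such that $f$ maps a neighbourhood of $x$ in $P(x)$, of uniform size, into $P(fx)$. For $\bar x \in \Ws_\delta(x)$ and $y$ close to $x$, define
\[
    y' = \Wu_{loc}(y) \cap P(x)
    \quad \text{and} \quad
    \bar y = \Ws_{loc}(y') \cap \exp_{\bar x}(E^{cu}_{\bar x}),
\]
where only a small ball in $E^{cu}_{\bar x}$ is used. These points depend continuously on $(x,\bar x,y)$.

\begin{lemma} \label{lemma-hol}
If $\delta$ is small, each $v \in \Ec_x$ is asymptotic to a unique $H_{x\bar x}v \in \Ec_{\bar x}$. The map $H_{x\bar x}$ is continuous in $(x,\bar x)$ and, uniformly,
\[
    \bar y - \bar x = H_{x \bar x}\,\pi^c(y-x) + o(d(x,y)).
\]
\end{lemma}
\begin{proof}
Below, $C$ denotes constants independent of $\delta$. Let $0 < r = d(x,y) < \delta$. By transversality, $y'-x$ is the $E^{cs}$ component of $y-x$ up to $o(r)$. Let $n$ be the first integer with $r\sigma_n \ge \delta$. In exponential charts along the orbit of $x$, the diffeomorphism is given by maps $F_j$ with $F_j(0)=0$ and bounded $C^2$ norms. Let $p_j$, $y_j$, and $\bar y_j$ be the coordinates of $f^j \bar x$, $f^j y'$, and $f^j \bar y$. By induction on $j \le n$, these points stay within $C\delta$ of the origin, $f^j y'$ lies in $P(f^j x)$, and
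\[
    |y_j| \le C r \sigma_j, \qquad
    |p_j| \le C \delta \nu_j, \qquad
    |\bar y_j - y_j| \le C \delta \nu_j.
\]
Put $\Delta_j = \bar y_j - y_j - p_j$. Since $|F_j(a+b)-F_j(a)-F_j(b)| \le C|a||b|$,
\[
    \Delta_{j+1} = DF_j(0)\,\Delta_j + e_j
    \quad \text{where} \quad
    |e_j| \le C\delta\,|\Delta_j| + C r \beta_j.
\]
At the final time, $|\Delta_n| \le C\delta\nu_n \le C r \beta_n$. At time zero, $\bar y_0 - p_0$ is a chord of a disc nearly parallel to $E^{cu}_x$. So the stable component of $\Delta_0$ has norm at most $\eta|\Delta_0| + Cr$, where $\eta \to 0$ as $\delta \to 0$.

Let $\Theta = \max_{j \le n} |\Delta_j|/\beta_j$. Solve the recurrence forward from time $0$ for the $\Es$ component and backward from time $n$ for the $E^{cu}$ component. As $\|Tf|_{\Es}\| < \beta < m(Tf|_{E^{cu}})$, both sums are dominated by geometric series, and
\[
    \Theta \le C(\eta+\delta)\,\Theta + Cr.
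\]
For small $\delta$, this gives
\begin{equation} \label{second}
    |\Delta_j| \le C r \beta_j \qquad (0 \le j \le n).
\end{equation}

Now take any sequence of triples $(x,\bar x,y)$ with $r \to 0$, so that $n \to \infty$. By \eqref{second} with $j=0$, we may pass to a subsequence along which $x$ and $\bar x$ converge and
\[
    (y'-x)/r \to v \in E^{cs}, \qquad (\bar y - \bar x)/r \to \bar v \in E^{cu}.
\]
Dividing \eqref{second} by $r$ gives $|Tf^j \bar v - Tf^j v| \le C\beta_j$ for all $j$. Then $|Tf^j \bar v| = O(\sigma_j)$, so $\bar v$ has no unstable component. The stable component of $v$ has iterates of size $O(\nu_j)$. Hence $\bar v$ is asymptotic to $\pi^c v$.

Taking $y = \exp_x(rv)$ for a unit vector $v \in \Ec_x$ proves that $H_{x\bar x}v$ exists, with $|Tf^j H_{x \bar x} v - Tf^j v| \le C\beta_j$ for all $j \ge 0$. This is a closed condition on $(x,\bar x,v,H_{x\bar x}v)$, so uniqueness implies continuity. Finally, every subsequential limit above satisfies $\bar v = H_{x\bar x}\pi^c v$, which is the uniform estimate in the statement.
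\end{proof}

\begin{proof}[Proof of \eqref{prop-hol}]
Since being asymptotic is an equivalence relation, the maps $H_{x \bar x}$ extend to all pairs on a stable leaf and satisfy $H_{x'x''}H_{xx'} = H_{xx''}$. They therefore lift the stable flows. Using $f\inv$, one lifts the unstable flows.

Suppose first that $w$ consists of one stable flow, run for a short time, and let $\bar x = wx$. Define
\[
    \tau(w,x,y) = [wy',\bar y]\; w\; [y,y'].
\]
This word takes $y$ to $\bar y$, and both brackets are zero when $y=x$. Thus (1) and (2) hold. Unstable flows are handled in the same way. In general, divide each entry of $w \in \cK$ into a fixed large number of equal parts and compose the words for the parts.
\end{proof}

\section{Smoothness} \label{sec-smooth}

This section proves \eqref{thm-manifold}. For $y \in M$, let $T_y \subset T_yM$ be the cone of all limits of sequences $(y_n-y)/r_n$, where $y_n \to y$ leafwise and $r_n \to 0^+$. Put $V_y = T_y \cap \Ec_y$.

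\begin{lemma} \label{lemma-cone}
These cones have the following properties.
\begin{enumerate}
    \item $T_y = \Es_y + V_y + \Eu_y$, and $H_w(y)V_y = V_{wy}$ for every word $w$.
    \item If $y_n \to y$ leafwise, then every vector of $T_y$ is a limit of vectors of $T_{y_n}$.
    \item If $y_n$ and $y_n'$ converge leafwise to $y$, $r_n \to 0^+$, and $(y_n'-y_n)/r_n \to v$, then $v \in T_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $(y_n-y)/r_n \to v \in T_y$ as in the definition. Moving $y_n$ a distance $O(r_n)$ along its stable or unstable leaf adds any given vector of $\Es_y$ or $\Eu_y$ to the limit. Also, the points $\tau(w,y,y_n)\,y_n$ yield the vector $H_w(y)\pi^c v$ at $wy$. In both cases the new sequence converges leafwise, by \eqref{cor-joint}. Using $w\inv$ as well, we obtain (1).

For the other items, write $y_n = u_n y$ as in \eqref{cor-joint}. Then $H_{u_n}(y)$ tends to the identity, so (2) follows from (1). In (3), the points $z_n = \tau(u_n\inv,y_n,y_n')\,y_n'$ converge leafwise to $y$, and $(z_n-y)/r_n \to \pi^c v$ by \eqref{prop-hol}. Hence $v \in T_y$ by (1).
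\end{proof}

Fix a plaque $S$ through $y$ and work in a chart. The next argument is standard in non-smooth analysis; see \cite[Chapter 4]{AF}.

\begin{lemma} \label{lemma-linear}
$T_y$ is a linear subspace.
\end{lemma}
\begin{proof}
Item (3) above shows that $T_y = -T_y$. We claim that for $v \in T_y$,
\[
    \dist(z+tv,\,S) = o(t) \quad \text{as } z \to y \text{ in } S \text{ and } t \to 0^+.
\]
Fix $\ep>0$. For $z$ near $y$ and $t$ small, the set
\[
    \{ (s,z') \in [0,t] \times S : |z'-z-sv| \le \ep s \}
\]
is compact and contains $(0,z)$. Take an element with $s$ maximal. By item (2), $T_{z'}$ contains a vector within $\ep/2$ of $v$. If $s<t$, a sequence defining that vector produces an element with larger $s$. So $s=t$, which proves the claim.

If $(y_n-y)/r_n \to v' \in T_y$, apply the claim with $z=y_n$ and $t=r_n$ to find that $v'+v \in T_y$.
\end{proof}

\begin{proof}[Proof of \eqref{thm-manifold}]
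By \eqref{lemma-cone}, the subspaces $T_z$ have constant dimension along the class and vary continuously with $z \in S$. Put $y$ at the origin and let $\pi$ be the orthogonal projection onto $T_y$. By item (3), all chords of $S$ near $y$ are nearly parallel to $T_y$. So, near $y$, the set $S$ is the graph of a Lipschitz function whose domain $A$ is a closed subset of a small ball in $T_y$.

Suppose points $a \notin A$ come arbitrarily close to the origin. Let $\pi z$, with $z \in S$, be a point of $A$ nearest to $a$. Then $\pi T_z$ lies in a half-space. This is impossible, as $T_z$ is close to $T_y$. Thus $A$ contains a neighbourhood of the origin.

A Lipschitz function is differentiable wherever the tangent cone of its graph is a linear subspace. Since $T_z$ is continuous, the function is $C^1$. Every point therefore lies in a plaque which is a $C^1$ submanifold. In the leaf topology, the class is Hausdorff, connected, and $\sigma$-compact, and these plaques form an atlas for it.
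\end{proof}

\section{Families of degree one} \label{sec-essential}

\begin{notation}
Fix $x \in M$, write $T=T_x$ and $V=V_x$, and let $S$ be a small plaque through $x$. Use a $C^1$ chart with values in $T_xM$ which sends $x$ to the origin, has derivative the identity there, and takes $S$ to an open subset of $T$. If $y$ and $wy$ lie in the chart, regard
\[
    \hH_w(y) = H_w(y) \circ \pi^c_y
\]
as a linear map of $T_xM$ to itself. A word $w$ is \emph{$\ep$-small} if $wx \in S$, $|wx|<\ep$, and $\|\hH_w(x) - \pi^c_x\| < \ep$. This is an open condition on $w$. It places no bound on the length of $w$.
\end{notation}

\begin{prop} \label{prop-essential}
For every $\ep>0$, there are $r \in (0,\ep)$ and a continuous family of $\ep$-small words $w(t)$, indexed by the closed unit ball of\, $T$, such that $w(0)$ is trivial and
\[
    |w(t)x - rt| < \ep r \quad \text{for all } t.
\]
\end{prop}

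We first refine \eqref{cor-paths} so as to control the holonomy.

\begin{lemma} \label{lemma-lift}
For every $\ep>0$, there is a neighbourhood of $x$ in $S$ in which every path starting at $x$ is a uniform limit of paths $s \mapsto u(s)x$, where $u$ is a continuous path of $\ep$-small words.
\end{lemma}
\begin{proof}
Let $X$ be the bundle of linear isomorphisms $\Ec_x \to \Ec_y$ over $y \in M$. It is a topological manifold on which the flows act by \eqref{prop-hol}. This action commutes with the right action of $GL(\Ec_x)$. Trivialize $X$ near $x$, and let $\hat S$ be a plaque through $(x,I)$. By \eqref{cor-joint} on $M$, each $y \in S$ close to $x$ lies below a point $(y,A) \in \hat S$ with $A$ close to $I$.

Suppose $(y,A) \in \hat S$ is close to $(x,I)$ and $B$ is close to $I$. Then
\begin{equation} \label{coset}
    (y,AB) \in \hat S \quad \Longleftrightarrow \quad (x,B) \in \hat S.
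\end{equation}
To see this, use \eqref{cor-joint} on $X$ to write $(y,A) = u(x,I)$ with $u$ close to a word $v\inv v$. Then $u(x,B) = (y,AB)$, and leafwise joint continuity, applied to $u$ and to $u\inv$, gives the two implications.

By \eqref{coset}, the locally closed set $\{B : (x,B) \in \hat S\}$ is a local subgroup of $GL(\Ec_x)$. By the local form of Cartan's closed subgroup theorem \cite{Pon}, it agrees near $I$ with the exponential of a neighbourhood of zero in a subalgebra $\mathfrak l$. Choose a linear complement $\mathfrak m$. Every $A$ near $I$ is uniquely $\exp Y \exp Z$ with $Y \in \mathfrak m$ and $Z \in \mathfrak l$ small. So, by \eqref{coset}, for $y \in S$ near $x$ there is exactly one small $Y(y) \in \mathfrak m$ with $(y,\exp Y(y)) \in \hat S$. The function $Y$ has closed graph and is therefore continuous, and $Y(x)=0$.

A path $c$ near $x$ thus lifts to the path $(c,\exp Y(c))$ in $\hat S$, which stays near $(x,I)$. Apply \eqref{cor-paths} to the lift.
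\end{proof}

Fix a sequence $r_n \to 0^+$ and a non-principal ultrafilter on $\mathbb N$. The phrase ``for most $n$'' means for a set of $n$ in the ultrafilter. Call a unit vector $v \in V$ a \emph{direction} if for every $\ep>0$ there is a compact set of $\ep$-small words which, for most $n$, contains a path $a(s)$, $0 \le s \le 1$, with
\begin{equation} \label{step}
    |a(s)x - a(0)x| \le r_n \ \text{ for all } s,
    \qquad
    |a(1)x - a(0)x - r_n v| \le \ep r_n.
\end{equation}
Let $\Lambda \subset T$ be the span of $\Es_x$, $\Eu_x$, and all of the directions. The next two lemmas together prove \eqref{prop-essential}.

\begin{lemma} \label{lemma-fill}
The conclusion of \eqref{prop-essential} holds with the unit ball of $\Lambda$ as the index set.
\end{lemma}
\begin{proof}
Let $v_1,\dots,v_j$ be a maximal independent set of directions. Write $t \in \Lambda$ as $t^s + t^u + \sum t_i v_i$, and fix an integer $b$ such that $|t_i| \le b$ when $|t| \le 1$. Below, $C$ denotes constants depending only on this basis and on the splitting at $x$. We choose, in this order, a large integer $m$, a small $\eta>0$, and a large $n$ for which every $v_i$ has a path $a_i$ satisfying \eqref{step} with $\eta$ in place of $\ep$. The paths lie in compact sets of $\eta$-small words which do not depend on $n$.

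For $0 \le s \le 1$, let $g_{i,s}$ be the map
\[
    y \ \longmapsto\ z = \tau(a_i(s),x,y)\,y
      \ \longmapsto\ \tau(a_i(0)\inv,\,a_i(0)x,\,z)\,z.
\]
Define $g_{i,-s}$ by exchanging $a_i(s)$ and $a_i(0)$. Each of these maps moves $y$ by a word which depends continuously on $s$ and $y$. By \eqref{prop-hol}, if $\eta$ is small and $n$ is large, then for $|y| \le Cm r_n$,
\[
    \bigl| g_{i,\pm s}(y) - \pi^c_x\bigl(y \pm (a_i(s)x - a_i(0)x)\bigr) \bigr| \le r_n/m.
\]
It follows that $|g_{i,s}(y) - \pi^c_x y - s r_n v_i|$ is at most $Cr_n$ for all $s \in [-1,1]$, and at most $2r_n/m$ for $s \in \{-1,0,1\}$.

Write $mt_i$ as the sum of the numbers
\[
    s_{i,l} = \operatorname{sgn}(t_i)\,\min\bigl(1,\max(0,\,m|t_i|-l)\bigr),
    \qquad 0 \le l < bm.
\]
They depend continuously on $t$, and for each $i$ at most one is not an integer. Put $r = mr_n$. Starting at $x$, apply all of the maps $g_{i,s_{i,l}}$ in a fixed order. Then move along an unstable leaf until the $\Eu_x$ coordinate has changed by $rt^u$, and along a stable leaf until the $\Es_x$ coordinate has changed by $rt^s$. This defines a continuous family of words $w(t)$. Adding the errors gives
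\[
    |w(t)x - rt| \le C r_n = Cr/m,
\]
which is less than $\ep r$ if $m$ is large.

For large $n$, each point produced along the way lies in $S$, by \eqref{cor-joint} and compactness. Moreover, $\hH_{w(t)}(x)$ is a product of at most $Cm$ linear maps, each of which is as close to $\pi^c_x$ as we wish once $\eta$ is small and $n$ is large. So $w(t)$ is $\ep$-small, and $r<\ep$. Finally, $w(0)$ fixes $x$ and acts as the identity on $\Ec_x$. Replace $w(t)$ by $w(t)w(0)\inv$.
\end{proof}

\begin{lemma}
$\Lambda = T$.
\end{lemma}
\begin{proof}
Suppose not. Choose a complement $\Lambda' \subset V$ of $\Lambda$ in $T$, and let $\pi:T \to \Lambda$ be the projection along $\Lambda'$. We first prove the following, where a continuum is a compact connected set.
\begin{quote}
\textbf{Claim.} For every $\ep>0$, there is a continuum $\mathcal C$ of $\ep$-small words such that $\pi$ is constant on $\mathcal C x$, but $\mathcal C x$ is not a single point.
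\end{quote}

Take $\eta$ much smaller than $\ep$. Let $w(t)$ be given by \eqref{lemma-fill} for $\eta$, with $t$ in the unit ball $D$ of $\Lambda$. For all $y$ in a neighbourhood of $x$ in $S$, the points $w(t)y$ lie in $S$ within $2\eta r$ of $rt$, and $\hH_{w(t)}(y)$ is within $2\eta$ of $\pi^c_x$. Inside this neighbourhood, let $c:[0,1] \to \Lambda'$ be a short non-constant segment starting at $x$. By \eqref{lemma-lift}, $c$ is a uniform limit of paths $u_i(s)x$ where every $u_i(s)$ is $\eta$-small.

For large $i$, the map
\[
    D \times [0,1] \to \Lambda, \qquad (t,s) \mapsto \pi\bigl(w(t)u_i(s)x\bigr)
\]
has no zeros on $\partial D \times [0,1]$ and has degree one in $t$. By the Leray--Schauder continuation principle \cite{LS}, its zero set contains a continuum $Z_i$ which meets both $D \times \{0\}$ and $D \times \{1\}$. The words $w(t)u_i(s)$ with $(t,s) \in Z_i$ are $\ep$-small. They prove the claim unless they all take $x$ to one point $z_i$.

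Suppose this happens for every large $i$. Along a subsequence, $z_i \to z$ and $Z_i$ converges in the Hausdorff metric to a continuum $Z$ which meets both ends. Then $w(t)c(s) = z$ for all $(t,s) \in Z$. Choose $(t_0,0) \in Z$, so that $z = w(t_0)x$. For $(t,s) \in Z$, the word $w(t)\inv w(t_0)$ takes $x$ to $c(s)$. Its holonomy is $H_{w(t)}(c(s))\inv H_{w(t_0)}(x)$, so it is $\ep$-small. These words form the required continuum, and the claim is proved.

Let $\cK$ be a compact neighbourhood of $\mathcal C$ consisting of $\ep$-small words. Fix two words of $\mathcal C$ which take $x$ to different points. For each $n$, join them by a polygonal path $a$ in $\cK$, so close to $\mathcal C$ that $\pi(a(s)x)$ varies by less than $r_n/n$. For large $n$, stop the path when $|a(s)x - a(0)x|$ first equals $r_n$, and reparametrize it by $[0,1]$. Along the ultrafilter, $(a(1)x-a(0)x)/r_n$ converges to a unit vector $v_\ep \in \Lambda'$. Any accumulation point of the vectors $v_\ep$ as $\ep \to 0$ is a direction lying in $\Lambda'$. This contradicts the definition of $\Lambda$.
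\end{proof}

\section{Laminations} \label{sec-lam}

This section proves \eqref{thm-lam} and \eqref{cor-dichotomy}. Keep the chart of the last section, and put $k = \dim T$. Now let $\pi$ be the orthogonal projection onto $T$ and $D$ the closed unit ball of $T$. Take $r$ and $w(t)$ from \eqref{prop-essential} for a small $\ep$, and define
\[
    Q = \{ a+b : a \in T,\ b \in T^\perp,\ |a|<r/2,\ |b|<r \}.
\]
There is an open neighbourhood $U \subset Q$ of $x$ in $M$ such that
\begin{equation} \label{near}
    |w(t)y - rt| < 2\ep r
    \quad \text{and} \quad
    \|\hH_{w(t)}(y) - \pi^c_x\| < 2\ep
\end{equation}
for all $y \in U$ and $t \in D$.

By Brouwer's theorem, $\pi(w(D)y)$ contains a ball in $T$. The image of a manifold of dimension less than $k$ under a $C^1$ map has zero measure in $T$. Hence $\dim AC(y) \ge k$ for all $y \in U$. This proves item (1) of \eqref{thm-lam}.

For $y \in U \cap M_k$, let $R_y$ be the leafwise connected component of $AC(y) \cap Q$ which contains $y$.

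\begin{lemma} \label{lemma-graph}
If $\ep$ is small, then $R_y \subset w(D)y$, and $R_y$ is the graph of a $C^1$ function on $\{a \in T : |a|<r/2\}$. The slopes of these graphs tend uniformly to zero with $\ep$.
\end{lemma}
\begin{proof}
Let $L$ be the part of $AC(y)$ inside the chart. It is a $k$-manifold, and $e(t) = w(t)y$ defines a continuous map $D \to L$. Choose a regular value $a$ of $\pi|_L$ with $|a|<\ep r$. The degree of $\pi e$ at $a$ is one. Modulo two, it is the sum of the degrees of $e$ at the finitely many points of $e(D) \cap \pi\inv(a)$. So $e$ has odd degree at one of these points, say $e(t_0)$. By \eqref{near}, $|t_0|<3\ep$ and the path $e(st_0)$ joins $y$ to $e(t_0)$ inside $Q$. Thus $e(t_0) \in R_y$. As $R_y$ is connected and misses $e(\partial D)$, the degree is odd at every point of $R_y$. Hence $R_y \subset e(D)$.

In particular, the closure of $R_y$ in $L$ is compact, lies within $2\ep r$ of $T$, and has its frontier over the sphere $|a| = r/2$. By \eqref{lemma-cone} and \eqref{near}, the tangent spaces of $R_y$ are within $o(1)$ of $T_y$, where $o(1)$ refers to $\ep \to 0$. Take a unit vector $v \in T_y$ and project it onto these tangent spaces. The result is a continuous vector field on $R_y$ of the form $v+o(1)$. An integral curve from $y$ exists up to time $r/4$, since it cannot reach the frontier sooner. Both of its ends are within $2\ep r$ of $T$, so $v$ is within $o(1)$ of $T$.

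Thus all tangent spaces of $R_y$ are within $o(1)$ of $T$. Then $\pi$ is a proper local diffeomorphism from $R_y$ to a ball, and so it is a diffeomorphism.
\end{proof}

Since $x$ and $\ep$ were arbitrary, the lemma has the following consequence.

\begin{cor} \label{cor-short}
The bundle $y \mapsto T_y$ is continuous on $M_k$. Moreover, for $z \in M_k$ and $\eta>0$, there are a neighbourhood $U'$ of $z$ and a compact set $\cK$ of words with the following property. If $y,y' \in M_k$ are joined by a leafwise continuous path in $U'$, then there is a path $v_s$ in $\cK$ such that $v_0$ is trivial, $v_1 y = y'$, every $v_s y$ is within $\eta$ of $z$, and $\hH_{v_1}(y)$ is within $\eta$ of $\pi^c_z$.
\end{cor}
\begin{proof}
Apply \eqref{lemma-graph} at $z$, write $y' = w(t)y$, and take $v_s = w(st)$.
\end{proof}

Now fix $\ep$ so that the slopes in \eqref{lemma-graph} are less than one. For $y \in U \cap M_k$, let $p(y)$ be the point where $R_y$ meets $T^\perp$. The aim is to extend $p$ to a $C^1$ submersion.

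Call a word $u$ \emph{adapted} to $y$ if $uy = p(y)$ and there is a path of words $u_s$, from a trivial word to $u$, with $u_s y \in Q$ for all $s$. Such words exist: $p(y) = w(t)y$ for some $t$ with $|t|<2\ep$, and one takes $u_s = w(st)$. Each adapted word gives a candidate derivative
\[
    J_u(y) = \Pi_{p(y)} \circ \hH_u(y),
\]
where $\Pi_z$ is the projection onto $T^\perp$ along $T_z$. Different words may give different candidates.

\begin{lemma} \label{lemma-strict}
Suppose $u$ is adapted to $y$.
\begin{enumerate}
    \item For every $\eta>0$, each $y' \in U \cap M_k$ close enough to $y$ has an adapted word $u'$ with $\|J_{u'}(y') - J_u(y)\| < \eta$.
    \item As $y'$ and $y''$ tend to $y$ in $U \cap M_k$,
    \[
        p(y'') - p(y') = J_u(y)(y''-y') + o(|y''-y'|).
    \]
\end{enumerate}
\end{lemma}
\begin{proof}
If $y'$ is close to $y$, the path $u_s y'$ stays in $Q$. So $uy'$ is a point of $R_{y'}$ close to $p(y)$. By the bound on the slope, it is joined to $p(y')$ by a short path in $R_{y'}$. In particular, $p$ is continuous at $y$. Apply \eqref{cor-short} at $z = p(y)$, with a tolerance much smaller than $\eta$, to the points $uy'$ and $p(y')$. The word $u' = v_1 u$ is adapted to $y'$, by way of the path $u'_s$ which follows first $v_0 u_s$ and then $v_s u$. This proves (1).

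For fixed $\eta$, the words $u'_s$ lie in a compact set and the points $u'_s y'$ lie in a compact subset of $Q$, independently of $y'$. So if $y''$ is also close to $y$, the path
\[
    s \mapsto \tau(u'_s,y',y'')\,y''
\]
stays in $Q$. Its initial point lies in $R_{y''}$, because $\tau(u'_0,y',y'')$ is joined to the trivial word $\tau(u'_0,y',y')$ by a short segment. Hence its endpoint lies in $R_{y''}$. By \eqref{prop-hol}, this endpoint is
\[
    p(y') + \hH_{u'}(y')(y''-y') + o(|y''-y'|).
\]
Slide it along $R_{y''}$ to $T^\perp$. The distance travelled is $O(|y''-y'|)$, and the tangent spaces along the way tend to $T_{p(y)}$. Therefore
\[
    p(y'') - p(y') = J_{u'}(y')(y''-y') + o(|y''-y'|).
\]
As $\eta$ was arbitrary, this proves (2).
\end{proof}

\begin{proof}[Proof of item (2) of \eqref{thm-lam}]
For $y \in U \cap M_k$, let $\mathcal J(y)$ be the closed convex hull of the maps $J_u(y)$. By the first part of \eqref{lemma-strict}, $\mathcal J$ is a lower semicontinuous set-valued map. The zero word is adapted to $x$, so $\Pi_x \in \mathcal J(x)$. Michael's theorem \cite{Mic} states that a lower semicontinuous map from a metric space to the non-empty closed convex subsets of a Banach space has a continuous selection, whose value at one point may be prescribed. Take such a selection $J$ with $J(x) = \Pi_x$.

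The linear maps which satisfy the second part of \eqref{lemma-strict} at $y$ form a closed convex set. So $J(y)$ satisfies it. Let $K$ be a compact neighbourhood of $x$ in the locally closed set $U \cap M_k$. By compactness and the continuity of $J$,
\[
    p(y'') - p(y') - J(y')(y''-y') = o(|y''-y'|)
\]
uniformly on $K$. Whitney's extension theorem now extends $p|_K$ to a $C^1$ map with derivative $\Pi_x$ at $x$.

Then $(\pi,p)$ is a $C^1$ chart taking a small neighbourhood $U_0$ of $x$ to a product of balls. We may assume $U_0 \subset U$ and $U_0 \cap M_k \subset K$. For $y \in U_0 \cap M_k$, the set $R_y \cap U_0$ is a $k$-manifold, is closed in $U_0$, and lies in the connected $k$-manifold $U_0 \cap p\inv(p(y))$. So the two are equal, and the chart is a lamination box.
\end{proof}

\begin{proof}[Proof of \eqref{cor-dichotomy}]
Let $k$ be the least dimension of a class. If $k=d$, then all classes are open, and $f$ is accessible because $M$ is connected. Otherwise, $M_k$ is compact by semicontinuity and is the required lamination. If its leaves are dense, then $M_k=M$.
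\end{proof}

\section{Proving \eqref{thm-decomp} and \eqref{cor-higher}} \label{sec-proving}

The link between ergodic components and accessibility classes is the following result of Burns and Wilkinson.

\begin{thm}[{\cite[Theorem 5.1]{BW}}] \label{thm-BW}
Let $f$ be a center bunched $C^2$ partially hyperbolic diffeomorphism. Suppose a measurable set agrees, up to zero volume, both with a union of stable leaves and with a union of unstable leaves. Then its set of Lebesgue density points is a union of accessibility classes.
\end{thm}

\begin{proof}[Proof of \eqref{thm-decomp}]
Choose countably many invariant sets which generate the invariant $\sigma$-algebra modulo null sets. By the Hopf argument, each satisfies the hypothesis of \eqref{thm-BW}. Replace each by its set of density points. Their indicator functions define a Borel map $\xi:M \to \{0,1\}^{\mathbb N}$ which is constant on classes. With $\bar\mu = \xi_*\mu$, the disintegration $\mu = \int \mu_\omega\,d\bar\mu(\omega)$ is the ergodic decomposition, and $\mu_x = \mu_{\xi(x)}$. As the sets $M_k$ are invariant, $\mu_x$ gives full measure to the one containing $x$, for almost every $x$.

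Cover $M_k$ by countably many lamination boxes. On $B^k \times \Sigma$, the map $\xi$ depends only on $t$, and it takes Lebesgue measure on $\Sigma$ to a measure absolutely continuous with respect to $\bar\mu$. So $dt|_\Sigma = \int \lambda_\omega\,d\bar\mu(\omega)$ with $\lambda_\omega$ carried by $\xi\inv(\omega)$. By uniqueness of the disintegration, $\mu_\omega = \rho\,da\,d\lambda_\omega$ on $B^k \times \Sigma$ for almost every $\omega$. This proves (1).

By (1), the set $M_k \cap \supp \mu_x$ is leafwise open and closed, so it is a union of classes. Its closure is $\supp \mu_x$. This too is a union of classes, since words act by homeomorphisms. For almost every $x$, the support is also the closure of the $f$-orbit of $x$, and (2) follows. In the setting of (3), the support is then a finite union of compact leaves. So each $\lambda_x$ is locally a finite sum of atoms, one for each plaque of the support.
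\end{proof}

\begin{proof}[Proof of \eqref{cor-higher}]
Under these hypotheses, the center leaves are uniformly $C^r$, and so are the stable and unstable holonomies between them \cite{HPS,PSW,Wil}. Let $S$ be a plaque through $x$. Its tangent spaces contain $\Es \oplus \Eu$, so the slice $S \cap W^c_{loc}(x)$ is a $C^1$ submanifold. By \eqref{lemma-leg} and \eqref{cor-joint}, holonomy along a path of stable and unstable legs takes the germ of the slice at one end onto the germ of the slice at the other. Thus any two germs of the slice are related by a local $C^r$ diffeomorphism of the center leaf. A $C^1$ submanifold with this property is $C^r$ \cite[Theorem B]{Wil}. By \eqref{prop-plaque}, the slices through nearby points of $S$ are images of this one under holonomies along a compact family of paths, so they are uniformly $C^r$.

Suppose this holds for every $r$. Journ\'e's theorem \cite{Jou} states that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth, with uniform bounds. Apply it first to the graphing function of $S \cap W^{cs}_{loc}(y)$, using the stable leaves and the slices. Then apply it to the graphing function of $S$, using these submanifolds and the unstable leaves.
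\end{proof}

\section{A non-ergodic example with dense classes} \label{sec-example}

Furstenberg constructed an analytic diffeomorphism of $\bbT^2$ of the form
\[
    h(a,b) = (a+\alpha,\ b+\theta(a))
\]
which is minimal, but not ergodic for Lebesgue measure \cite{Fur}. Note that $\|Dh^n\|$ grows at most linearly in $|n|$. Let $\Gamma$ be the fundamental group of a closed oriented hyperbolic surface, acting on $\bbT^2$ through a surjection $\Gamma \to \bbZ = \langle h \rangle$. Define
\[
    M = (T^1\mathbb H^2 \times \bbT^2)/\Gamma
\]
and let $f$ be the time-one map of the geodesic flow in the first factor.

This map preserves volume. The derivatives of its iterates grow at most linearly on the sum of the flow direction and the fiber direction. With this sum as center, $f$ is partially hyperbolic and center bunched. The stable and unstable leaves are horocycles in the first factor. So the classes are the images of the sets $T^1\mathbb H^2 \times \{z\}$, one for each orbit of $h$. Every class is dense. However, an $h$-invariant set of intermediate measure gives an $f$-invariant set of intermediate measure. Thus the ergodic components are not the closures of the classes. They are not the classes either, since the invariant volume on a class has infinite mass.

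\appendix
\section{Definitions} \label{sec-define}

A $C^1$ diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are a continuous $Tf$-invariant splitting $TM = \Es \oplus \Ec \oplus \Eu$ into non-zero bundles, a Riemannian metric, and positive continuous functions $\nu,\hat\nu,\gamma,\hat\gamma$ with $\nu,\hat\nu<1$ such that
\[
    \|Tf v^s\| < \nu < \gamma < \|Tf v^c\| < \hat\gamma\inv < \hat\nu\inv < \|Tf v^u\|
\]
at every point and for all unit vectors $v^s$, $v^c$, and $v^u$ in the three bundles. It is \emph{center bunched} if these can be chosen with $\max(\nu,\hat\nu) < \gamma\hat\gamma$. For an integer $r \ge 1$, it is \emph{$r$-bunched} if they can be chosen so that, for $1 \le j \le r$,
\[
    \nu < \gamma^j, \qquad \hat\nu < \hat\gamma^j, \qquad
    \nu < \gamma\hat\gamma^j, \qquad \hat\nu < \hat\gamma\gamma^j.
\]

The bundles $\Es$ and $\Eu$ integrate uniquely to continuous foliations $\Ws$ and $\Wu$ whose leaves are as smooth as $f$ \cite{BP,HPS}. The ball of radius $\delta$ about $x$ in its stable leaf is $\Ws_\delta(x)$. We write $E^{cs} = \Es \oplus \Ec$ and $E^{cu} = \Ec \oplus \Eu$. The system is \emph{dynamically coherent} if these two bundles are tangent to invariant foliations $W^{cs}$ and $W^{cu}$. Their intersection is then the center foliation $W^c$.

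A subset of a manifold is \emph{locally closed} if it is closed in some open set, or equivalently if it is locally compact. A measure is \emph{smooth} if it has a smooth positive density.

\begin{thebibliography}{99}

\bibitem{AF} J.-P. Aubin and H. Frankowska, \emph{Set-valued analysis}, Birkh\"auser, 1990.

\bibitem{AV} A. Avila and M. Viana, Stable accessibility with 2-dimensional center, \emph{Ast\'erisque} 416 (2020).

\bibitem{BP} M. Brin and Ya. Pesin, Partially hyperbolic dynamical systems, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 38 (1974).

\bibitem{BW-skew} K. Burns and A. Wilkinson, Stable ergodicity of skew products, \emph{Ann. Sci. \'Ecole Norm. Sup.} 32 (1999).

\bibitem{BW} K. Burns and A. Wilkinson, On the ergodicity of partially hyperbolic systems, \emph{Ann. of Math.} 171 (2010).

\bibitem{Eff} E. Effros, Transformation groups and $C^*$-algebras, \emph{Ann. of Math.} 81 (1965).

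\bibitem{Fur} H. Furstenberg, Strict ergodicity and transformation of the torus, \emph{Amer. J. Math.} 83 (1961).

\bibitem{GP} A. Gleason and R. Palais, On a class of transformation groups, \emph{Amer. J. Math.} 79 (1957).

\bibitem{Goto} M. Goto, On an arcwise connected subgroup of a Lie group, \emph{Proc. Amer. Math. Soc.} 20 (1969).

\bibitem{Ham} A. Hammerlindl, Ergodic components of partially hyperbolic systems, \emph{Comment. Math. Helv.} 92 (2017); arXiv:1409.8002.

\bibitem{HPS} M. Hirsch, C. Pugh, and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HS} V. Horita and M. Sambarino, Stable ergodicity and accessibility for certain partially hyperbolic diffeomorphisms with bidimensional center leaves, \emph{Comment. Math. Helv.} 92 (2017); arXiv:1603.00053.

\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

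\bibitem{Jou} J.-L. Journ\'e, A regularity lemma for functions of several variables, \emph{Rev. Mat. Iberoamericana} 4 (1988).

\bibitem{LP} M. Leguil and L. P. Pi\~neyr\'ua, Accessibility for dynamically coherent partially hyperbolic diffeomorphisms with 2D center, arXiv:2112.12762.

\bibitem{LZ} M. Leguil and Z. Zhang, $C^r$-prevalence of stable ergodicity for a class of partially hyperbolic systems, \emph{J. Eur. Math. Soc.} 24 (2022); arXiv:1507.03556.

\bibitem{LS} J. Leray and J. Schauder, Topologie et \'equations fonctionnelles, \emph{Ann. Sci. \'Ecole Norm. Sup.} 51 (1934).

\bibitem{Mic} E. Michael, Continuous selections I, \emph{Ann. of Math.} 63 (1956).

\bibitem{Pon} L. S. Pontryagin, \emph{Topological groups}, 2nd ed., Gordon and Breach, 1966.

\bibitem{PS} C. Pugh and M. Shub, Stable ergodicity and julienne quasi-conformality, \emph{J. Eur. Math. Soc.} 2 (2000).

\bibitem{PSW} C. Pugh, M. Shub, and A. Wilkinson, H\"older foliations, \emph{Duke Math. J.} 86 (1997); correction, 105 (2000).

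\bibitem{RSS} D. Repov\v{s}, A. Skopenkov, and E. \v{S}\v{c}epin, $C^1$-homogeneous compacta in $\bbR^n$ are $C^1$-submanifolds of $\bbR^n$, \emph{Proc. Amer. Math. Soc.} 124 (1996).

\bibitem{RH} F. Rodriguez Hertz, Stable ergodicity of certain linear automorphisms of the torus, \emph{Ann. of Math.} 162 (2005).

\bibitem{RHRHU} F. Rodriguez Hertz, J. Rodriguez Hertz, and R. Ures, Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle, \emph{Invent. Math.} 172 (2008).

\bibitem{RHV} J. Rodriguez Hertz and C. H. V\'asquez, Structure of accessibility classes, \emph{Discrete Contin. Dyn. Syst.} 40 (2020); arXiv:1706.01156.

\bibitem{Sus} H. Sussmann, Orbits of families of vector fields and integrability of distributions, \emph{Trans. Amer. Math. Soc.} 180 (1973).

\bibitem{Wil} A. Wilkinson, The cohomological equation for partially hyperbolic diffeomorphisms, \emph{Ast\'erisque} 358 (2013).

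\end{thebibliography}

\end{document}
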